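\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\renewcommand{\AA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\bD}{\mathbf D}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bN}{\mathbf N}
\newcommand{\bJ}{\mathbf J}
\newcommand{\sH}{\mathsf H}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{II}}
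\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\wX}{\widetilde X}
\newcommand{\wE}{\widetilde E}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\title{Stringy Chow rings of log terminal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a stringy Chow ring and a stringy cohomology ring, with integer coefficients, for every quasi-projective complex variety with log terminal singularities. They depend on no choice of resolution. For quotient singularities they are the rings of Abramovich--Graber--Vistoli and Chen--Ruan. In general the cohomology ring is finitely generated, and its mixed Hodge structure computes Batyrev's stringy $E$-function. We compute the Chow ring for toric varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

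\section{Introduction}

In \cite{CR} and \cite{AGV}, Chen--Ruan and Abramovich--Graber--Vistoli attach stringy rings $H^*_{st}(\cX)$ and $A^*_{st}(\cX)$ to a smooth Deligne--Mumford stack $\cX$. Kuang--Liu--Webb--Xu \cite{KLWX} compute the integral ring $A^*_{st}(\cX)$ for weighted blowups and study its finite generation. By \cite{Y1,Y2}, the Hodge numbers of $H^*_{st}(\cX)$ are Batyrev's stringy Hodge numbers of the coarse space. Batyrev's invariants \cite{B1,B2} make sense for all log terminal singularities, and the problem of finding a cohomology theory behind them goes back to Batyrev--Dais \cite{BD}.

Candidates were proposed for toroidal singularities in \cite{Bo} and for Calabi--Yau hypersurfaces in toric varieties in \cite{BM}. Recently Huang--Satriano--Usatine \cite{HSU} gave, for every log terminal variety, mixed Hodge structures that compute its stringy Hodge numbers. These are graded vector spaces attached to a chosen crepant resolution by an Artin stack. We know of no earlier construction of a stringy \emph{product} in this generality. Resolving by weighted blowups does not give one, since by \cite{KLWX} the ring changes with each further blowup. In this article we construct the product directly from the singular variety.

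\subsection{Results}
Let $(X,\Delta)$ be a quasi-projective klt pair of dimension $n$ over $\CC$, with standard coefficients: $\Delta=\sum(1-1/r_j)\Delta_j$. The main case is $\Delta=0$; the boundary allows for stacks with stabilizers along divisors. For a log resolution with divisors $E_i$ of log discrepancies $a_i>0$ and open strata $E_I^\circ$, Batyrev's function is
\[
E_{st}(X,\Delta;x,y)=\sum_I E(E_I^\circ;x,y)\prod_{i\in I}\frac{xy-1}{(xy)^{a_i}-1}.
\]

\begin{theorem}[Proposition \ref{prop:groups} and Theorem \ref{thm:ring}]
The pair $(X,\Delta)$ has a canonical commutative $\QQ_{\ge0}$-graded ring $A^*_{st}(X,\Delta)$ and a canonical supercommutative $\QQ_{\geq0}$-graded ring $H^*_{st}(X,\Delta)$, related by a multiplicative cycle class map. The ring $H^*_{st}(X,\Delta)_\QQ$ has a mixed Hodge structure compatible with the product, and
\begin{equation}\label{eq:E}
\sum_{p,q}\big(h^{p,q}(H_{st}^{\mathrm{even}})-h^{p,q}(H_{st}^{\mathrm{odd}})\big)x^{n-p}y^{n-q}=E_{st}(X,\Delta;x,y).
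\end{equation}
\end{theorem}

The definition involves no stack and no obstruction bundle. It nevertheless recovers the orbifold rings, torsion included.

\begin{theorem}[Theorem \ref{thm:orb}]
Let $\cX$ be a smooth separated Deligne--Mumford stack with trivial generic stabilizer and quasi-projective coarse pair $(X,\Delta)$. There are isomorphisms of graded rings, with integer coefficients,
\[
A^*_{st}(\cX)\cong A^*_{st}(X,\Delta),\qquad H^*_{st}(\cX)\cong H^*_{st}(X,\Delta).
\]
\end{theorem}

Since $E_{st}$ need not be a polynomial, \eqref{eq:E} forces $H^*_{st}$ to have infinite rank in general. The product restores finiteness.

\begin{theorem}[Theorem \ref{thm:fg}]
The ring $H^*_{st}(X,\Delta)$ is finitely generated. More precisely, the divisors $E_i$ of a suitable log resolution have classes $\theta_i\in H^{2a_i}_{st}(X,\Delta)$, and $H^*_{st}(X,\Delta)$ is a finite module over the subring that they generate.
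\end{theorem}

Our last result extends the presentation of \cite{BCS,JT} to fans that are not simplicial.

\begin{proposition}[Proposition \ref{prop:toric}]
If $X$ is a quasi-projective $\QQ$-Gorenstein toric variety, then $A^*_{st}(X)$ is the deformed group ring of its fan modulo the linear relations.
\end{proposition}

Two features of the orbifold case are lost. The Hodge structure is not always pure for projective $X$. No theory satisfying \eqref{eq:E} can avoid this, because stringy Hodge numbers can be negative \cite{SU}. Also, when $X$ has a crepant resolution, our groups can be larger than those of the resolution; see Remark \ref{rem:conifold}.

The idea of the construction is as follows. Classes are cycles on a space of formal discs in $X$, with codimension measured by the canonical divisor. To multiply two classes we impose one at $t=0$ and the other at $t=\eps$, and let $\eps$ tend to $0$. When a disc is deformed, its points of contact with the singular locus can move away from the origin. Remembering these extra points gives schemes of finite type. We allow only those extra points that can be smoothed away. Forgetting them is then a flat map of the correct dimension, and a bar construction removes their contribution.

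Several ingredients are borrowed. The finite type models are those of Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dr}; for sheaves on such models see \cite{BNS}. The collision of points and the proof of associativity by residues on three diagonals follow the theory of chiral algebras \cite{BeDr,KV}. Contact loci and twisted arcs come from \cite{DL,ELM,Y1}, and a relation between arcs and the deformed group ring appears in \cite{AS}. The proof of finite generation has the same form as that of Evens \cite{Ev} for group cohomology. The associated graded group in that proof is the log cohomology used by Ganatra--Pomerleano \cite{GP} to study symplectic cohomology.

\subsection{Conventions and notation}
We work over $\CC$. Chow groups of quotient stacks are those of \cite{EG}. We write $DM$ for Voevodsky's stable $\infty$-category of motives with integer coefficients. Fractional powers of $\ZZ(1)[2]$ are formal shifts of grading. A shift by $\ZZ(-a)[-2a]$ adds $2a$ to the degree and $(a,a)$ to the Hodge type, and does not change the parity. Koszul signs are taken with respect to parity. A unit $f$ on a smooth variety has a class $\{f\}$ in motivic cohomology $H^{1,1}$ and in singular cohomology $H^1$, and $\{f,g\}=\{f\}\cup\{g\}$.

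\section{Stringy Chow rings of log terminal pairs}\label{s:main}

The construction starts from three pieces of data:
\begin{itemize}
\item a klt pair $(X,\Delta)$ of dimension $n$, as above;
\item a hyperplane section $D=\{x_0=0\}$ for an embedding $X\subset\PP^N$, such that $V=X\setminus D$ is closed in $\AA^N$ and disjoint from $\Delta$;
\item an \'etale morphism $u=(u_1,\dots,u_n):V\to\AA^n$.
\end{itemize}
To find $D$, take a hypersurface of large degree containing the complement of a small open set in a projective closure of $X$. If $D$ and $D''$ are two choices then $D+D''$ is another, by the Segre embedding. The result will not depend on $D$ or $u$. Put
\[
K=\operatorname{div}(du_1\wedge\dots\wedge du_n)+\Delta .
\]
This is a $\QQ$-Cartier divisor supported on $D$ that represents $K_X+\Delta$.

\subsection{Towers}\label{sec:towers}
A \emph{tower} is a scheme $Z=\varprojlim Z_m$, where the $Z_m$ are separated of finite type and the maps $Z_{m+1}\to Z_m$ are iterated affine bundles, together with locally constant functions $\delta_m:Z_m\to\QQ$ such that $\delta_{m+1}-\delta_m$ is the relative dimension. A smooth variety is a constant tower, with $\delta$ its dimension.

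Subsets of $Z$ are always preimages of constructible subsets of some $Z_m$, so they are determined by their $\CC$-points. A locally closed subset $W$, with its reduced structure and the same $\delta_m$, is a tower. If $W$ is irreducible, its \emph{codimension} is $\delta_m-\dim W_m$. A morphism $Z'\to Z$ is \emph{admissible} if for $m'\gg m\gg0$ the map $Z'_{m'}\to Z_m$ is flat with reduced fibers of pure dimension $\delta'_{m'}-\delta_m$. It is \emph{proper} if it is the base change of a proper morphism to some $Z_m$, and $\delta'$ is the pullback of $\delta$.

By homotopy invariance, $M(Z)=M^c(Z_m)(-\delta_m)[-2\delta_m]\in DM$ is independent of $m$. Two presentations of the same scheme are interleaved by smooth surjections, so they give the same $M(Z)$ provided they give the same codimensions. The motivic cohomology and Betti realization of $M(Z)$ are
\[
H^{j,i}(Z)=CH_{\delta_m-i}(Z_m,2i-j),\qquad H^j(Z)=H^{BM}_{2\delta_m-j}(Z_m(\CC),\ZZ),
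\]
where groups with a nonintegral index are zero. We put $A^i=H^{2i,i}$, and write $\sH$ for either of the two theories. We use the following standard facts \cite{VSF}.
\begin{enumerate}
\item[(H1)] There are admissible pullbacks, proper pushforwards, external products, and localization sequences with boundary maps $\partial$, satisfying the usual compatibilities. Pushforward along a finite bijective map is an isomorphism.
\item[(H2)] If the $Z_m$ are smooth, then $\sH(Z)$ is the ordinary motivic or singular cohomology of $Z_m$, shifted by the codimension of $Z$. If $s:Z\to\AA^1$ is smooth, then $\partial(\{s\}\cup\eta)=\eta|_{s=0}$ for $\eta\in\sH(Z)$.
\item[(H3)] We have $H^{j,i}(Z)=0$ for $j>2i$. If all components of $Z$ have codimension at least $c$, then $H^{j,i}(Z)=0$ for $i<c$ and $H^j(Z)=0$ for $j<2c$.
\end{enumerate}

The operations in (H1) exist at the level of cycles. Indeed, after a formal shift making $\delta$ integral, $M(Z)(k)[2k]$ is represented for $k\gg0$ by the presheaf $\varinjlim_m z_{equi}(Z_m\times\AA^k,\delta_m)$. Flat pullback, proper pushforward and external product are defined on these presheaves and satisfy their identities strictly \cite[Chapters 2, 4, 5]{VSF}. So a simplicial tower $Z_\bullet$ with admissible structure maps has a motive
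\[
M(Z_\bullet)=\operatorname{holim}_jM(Z_j).
\]
Our simplicial towers are degenerate in high dimensions. The limit is therefore finite, and $M(Z_\bullet)$ is a geometric motive, with a Hodge realization \cite{Hu}.

A subset $W_\bullet\subset Z_\bullet$ is \emph{saturated} if its terms are each other's preimages under all structure maps. Facts (H1) and (H2) extend to simplicial towers, with localization along saturated closed subsets. A saturated closed subset of pure codimension $i$ has a class in $A^i(Z_\bullet)$.

\subsection{Multi-discs}
Let $T$ be a smooth variety and let $p=(p_1,\dots,p_k)$ be a possibly empty list of functions on $T$, called \emph{markings}.

\begin{definition}
A \emph{multi-disc} over $\Spec R\to T$ is a pair $(q,\gamma)$, where $q\in R[t]$ is monic and $\gamma\in X(A)$ pulls the ideal of $D$ back to $qA$. Here
\[
\pi=q\cdot\prod_i(t-p_i),\qquad A=\varprojlim_m R[t]/(\pi^m).
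\]
Its \emph{support} is the zero set of $\pi$ and its \emph{degree} is $\deg q$. The functor of multi-discs is $\bD(p)$.
\end{definition}

Over $\CC$, a multi-disc consists of one \emph{germ} $\Spec\CC[[t-a]]\to X$ for each $a$ in its support. An infinitesimal deformation of it, over a given deformation of the point of $T$, is the same as a deformation of these germs, because Weierstrass preparation then determines $q$.

In general $\pi$ is a nonzerodivisor in $A$. An invertible ideal of $A$ containing a power of $\pi$ defines a relative Cartier divisor on $\AA^1_R$, so it is generated by a monic polynomial of locally constant degree. In particular $\deg\gamma^*K$ is locally constant on $\Spec R$.

For affine complete intersections the next lemma is essentially \cite[Section 3]{Dr}.

\begin{lemma}\label{lem:newton}
There is a constant $c$ such that, for $m\gg0$, the group $\pi^mA^n$ acts freely on $\bD(p)$, fixing $q$, translating $u(\gamma)$, and fixing $\gamma$ modulo $\pi^{m-c}$. In each degree the quotient $\bD_m(p)$ is a separated scheme of finite type, and $\bD(p)\to\bD_m(p)$ is a trivial torsor.
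\end{lemma}
\begin{proof}
As $u$ is \'etale, we can write $V=\Spec\CC[u,w]/(F_1,\dots,F_l)$ with $w=(w_1,\dots,w_l)$ and $\partial F/\partial w$ invertible on $V$. We may arrange that $w_i=x_i/x_0$ for $i\le N$. A multi-disc has homogeneous coordinates $[q:qw_1:\dots:qw_N]$ with entries in $A$. Hence $z=(u,w)$ lies in $\pi^{-c_0}A^{n+l}$ for a fixed $c_0$. Conversely, a solution $z\in\pi^{-c_0}A^{n+l}$ of $F=0$ comes from a multi-disc exactly when
\begin{equation}\label{eq:star}
qw_1,\dots,qw_N\in A,\ \text{ and modulo $\pi$ the point $[q:qw_1:\dots:qw_N]$ is defined and avoids $\overline X\setminus X$.}
\end{equation}
This is a locally closed condition on $z$ modulo $\pi A$.

Newton's method gives a constant $c_1$ with the following property. If $z\in\pi^{-c_0}A^{n+l}$ and $F(z)\in\pi^kA^l$ with $k>2c_1$, then $F(u,w')=0$ for exactly one $w'\in w+\pi^{c_1+1}A^l$, and $w'-w\in\pi^{k-c_1}A^l$. Indeed, $\det(\partial F/\partial w)$ is invertible modulo the ideal $(F)$, so for large $k$ the matrix $J=(\partial F/\partial w)(z)$ is invertible over $A[1/\pi]$. The poles of $J^{-1}$ and of the Taylor coefficients of $F$ at $z$ are bounded in terms of $c_0$. So $b\mapsto b-J^{-1}F(u,w+b)$ is a contraction of $\pi^{c_1+1}A^l$ if $c_1$ is large.

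Applying this to $(u+a,w)$, with $a\in\pi^mA^n$, defines the action. Call an element of $\pi^{-c_0}A$ truncated if it is $\pi^{-c_0}$ times a polynomial of degree less than $(m+c_0)\deg\pi$. Each orbit has exactly one point with $u$ truncated, and these points form a closed subscheme $\bD_m(p)$. Truncating $w$ maps it to the finite type scheme of triples $(q,u,w)$ with $u,w$ truncated that satisfy \eqref{eq:star} and $F(u,w)\in\pi^{m-c_2}A^l$, for a fixed $c_2$. Newton's method is a left inverse of this map, so the map is a closed immersion.
\end{proof}

In each degree we make $\bD(p)$ a tower by setting
\[
\delta_m=\dim T+nm\deg\pi-\deg\gamma^*K .
\]
Codimensions can be computed as follows. Let $Z\to\bD(p)$ be the base change of a scheme of finite type over some $\bD_m(p)$, with the same $\delta$. Suppose deformations in $Z$ are unobstructed over $T$, and that the relative tangent space at a $\CC$-point is an $A$-lattice $L$ in $\gamma^*T_V=A[1/\pi]^n$. Then $Z_m$ is smooth over $T$ with relative tangent space $L/\pi^mA^n$. Writing $\deg L$ for the index of $L$ relative to $A^n$, we get
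\begin{equation}\label{eq:codim}
\codim Z=\deg\gamma^*(-K)-\deg L .
\end{equation}

\begin{lemma}\label{lem:maps}
\begin{enumerate}
\item The union map, from the open subset of $\bD(p')\times_T\bD(p'')$ where the supports are disjoint to $\bD(p',p'')$, is \'etale and admissible.
\item Forgetting a marking is smooth and admissible. So is passing from $D+D''$ to $D$, for any choices $u'$ and $u$ of \'etale coordinates.
\end{enumerate}
\end{lemma}
\begin{proof}
The map in (1) is a base change of the multiplication of coprime monic polynomials, which is \'etale. It respects the translation actions, and $\delta_m-\dim T$ is additive.

In (2) the map restricts $\gamma$ from a ring $A'$ to a ring $A$. Over an Artin local ring we have $A'=A\times A''$, and $\gamma$ maps $\Spec A''$ into the smooth variety $V$. So the map is formally smooth, hence smooth at finite levels. Its relative tangent space at levels $m'\gg m$ is the quotient of $\pi^mA^n\oplus\gamma^*T_V|_{A''}$ by the lattice spanned by the vectors $\pi'^{m'}\partial/\partial u'_i$. Taking determinants shows that this quotient has length $\delta'_{m'}-\delta_m$.
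\end{proof}

Let $X^\circ\subset X$ be the open set where $X$ and the support of $\Delta$ are smooth. Let $\cX^\circ$ be its root stack, of order $r_j$ along $\Delta_j$. A germ is \emph{regular} if it lifts to $\cX^\circ$; that is, if it lands in $X^\circ$ and its contact order with each $\Delta_j$ is divisible by $r_j$.

\begin{definition}
With $T$ a point, let $\bY\subset\bD(\emptyset)$ be the closure of the set of multi-discs whose germs are all regular. A germ is \emph{smoothable} if it lands in $V$ or is by itself a point of $\bY$. Let $\bZ(p)\subset\bD(p)$ be the set of multi-discs whose germs away from the markings are smoothable.
\end{definition}

\begin{lemma}\label{lem:Y}
The tower $\bY$ has pure codimension zero and equals $\bZ(\emptyset)$. The subset $\bZ(p)$ is closed. Smoothability does not depend on $D$.
\end{lemma}
\begin{proof}
Multi-discs in $\cX^\circ$ form a locally closed subset. They are unobstructed, and their tangent lattice is the pullback of $T_{\cX^\circ}$. This bundle has determinant $-K$, so the codimension is zero by \eqref{eq:codim}. Closure commutes with products and with preimage under open maps. By Lemma \ref{lem:maps}, a disjoint union therefore lies in $\bY$ exactly when both parts do, and $\bY$ is compatible with change of $D$. Finally, the complement of $\bZ(p)$ is the image, under the \'etale union map, of the open set of disjoint pairs in $\bD(p)\times(\bD(\emptyset)\setminus\bY)$.
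\end{proof}

\subsection{The stringy groups}\label{sec:groups}
Fix an integer $e\ge0$. Let $\bZ_j(p)$ be the open subset of $\bZ(p)\times\bY^j$ of tuples $(z;y_1,\dots,y_j)$ with pairwise disjoint supports and total degree at most $e$. These form a simplicial tower $\bZ_\bullet(p)$. The last face forgets $y_j$, the other faces take the union of two neighbors, and the degeneracies insert an empty multi-disc. All these maps are admissible by Lemmas \ref{lem:maps} and \ref{lem:Y}. The saturated subsets are those defined by conditions on the point of $T$ and on the germs at the markings.

Let $W\subset\bD(p)$ be a locally closed subset on which $q=\prod(t-p_i)^{k_i}$, for fixed $k_i$ with $\sum k_i\le e$. Write $\langle W\rangle\subset\bZ_\bullet(p)$ for the saturated subset where the germs at the markings form a point of $W$. Every saturated locally closed subset has a finite stratification by subsets of this form.

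\begin{lemma}\label{lem:bar}
Pullback along $\langle W\rangle\to W$ is an isomorphism $M(W)\cong M(\langle W\rangle)$.
\end{lemma}
\begin{proof}
Write $z=w\cup y_0$ with $w\in W$. This identifies $\langle W\rangle_j$ with the set of tuples $(w;y_0,\dots,y_j)$ in $W\times\bY^{j+1}$ with disjoint supports and total degree at most $e$. Inserting an empty multi-disc before $y_0$ is an admissible extra degeneracy for the augmentation to $W$.
\end{proof}

It follows that $H^{j,i}(\bZ_\bullet(p))=0$ for $j>2i$.

Now let $T$ be a point, with the single marking $0$. To analyze $\bZ_\bullet(0)$, choose a log resolution $f:\wX\to X$ of $D$ that is the blowup of an ideal $\mathfrak a$ cosupported in $D$. Put $\fb=\mathfrak a\,\cO_X(-D)$. Let $E=\sum E_i$ be the reduced preimage of $D$, and write
\[
K_{\wX}+E=f^*(K_X+\Delta)+\sum a_iE_i,\qquad f^*D=\sum d_iE_i,\qquad \fb\cO_{\wX}=\cO_{\wX}\big(-\sum b_iE_i\big).
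\]
For a vector $\nu=(\nu_i)$ of nonnegative integers with support $I$, let $C_\nu$ be the scheme of arcs in $\wX$ that pull each $E_i$ back to $\nu_i[0]$. Let $\wE_I\to E_I^\circ$ be the product of the punctured normal bundles of the $E_i$, for $i\in I$. It is smooth of dimension $n$. Taking leading coefficients exhibits $C_\nu$ as a limit of iterated affine bundles over $\wE_I$.

\begin{lemma}\label{lem:strata}
Let $F^k\subset\bZ_\bullet(0)$ be the closed subset where $\ord_0\gamma^*\fb\ge k$. Then $F^k\setminus F^{k+1}$ is the disjoint union of the open and closed subsets $\langle C_\nu\rangle$ with $b\cdot\nu=k$ and $d\cdot\nu\le e$. Moreover $C_\nu$ has codimension $a\cdot\nu$, and
\[
M(\langle C_\nu\rangle)=M(\wE_I)(-a\cdot\nu)[-2a\cdot\nu].
\]
\end{lemma}
\begin{proof}
The orders of $\mathfrak a$ and $D$ are upper semicontinuous. Their sum is constant on $F^k\setminus F^{k+1}$, so both are locally constant there. Consider a family of arcs over a reduced ring $R$ with $\ord\fb=k$ at every point. Then $\gamma^*\fb=t^kR[[t]]$, so the family lifts uniquely to $\wX$. The pullback of $E_i$ is defined by a monic divisor of $t^k$, which must be $t^{\nu_i}$ with $\nu_i$ locally constant. As $C_\nu$ is reduced, this proves the first claim. The tangent lattice of $C_\nu$ is the pullback of $T_{\wX}(-\log E)$, so \eqref{eq:codim} gives the codimension. The last claim follows from Lemma \ref{lem:bar}.
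\end{proof}

\begin{proposition}\label{prop:groups}
In each degree, the groups $A^*(\bZ_\bullet(0))$ and $H^*(\bZ_\bullet(0))$ stabilize as $e\to\infty$. The stable groups
\[
A^*_{st}(X,\Delta)\qquad\text{and}\qquad H^*_{st}(X,\Delta)
\]
are independent of $D$ and $u$. Each $H^j_{st}(X,\Delta)$ is a finitely generated abelian group, and \eqref{eq:E} holds.
\end{proposition}
\begin{proof}
Since all $a_i>0$, there is $\lambda>0$ with $a\cdot\nu\ge\lambda\,d\cdot\nu$ for all $\nu$. By Lemma \ref{lem:bar}, restriction from $e+1$ to $e$ is an isomorphism on the strata with $d\cdot\nu\le e$. The remaining strata have codimension at least $\lambda(e+1)$, so (H3) gives stabilization. Only finitely many strata contribute to each degree. By Lemma \ref{lem:strata} and Poincar\'e duality on $\wE_I$, the left side of \eqref{eq:E} is
\[
\sum_I\ \sum_{\operatorname{supp}\nu=I}E(E^\circ_I;x,y)\,(xy-1)^{|I|}(xy)^{-a\cdot\nu}.
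\]
Summing the geometric series gives $E_{st}$.

For independence, it is enough to show that the admissible map $\bZ'_\bullet(0)\to\bZ_\bullet(0)$, from the construction for $D'=D+D''$ to that for $D$, is an isomorphism on the stable groups. Stratify both sides by the order of $D$ at $0$, and let $C$ be the tower of arcs of one such order. The stratum in the target has motive $M(C)$. The stratum in the source maps admissibly to the open subset $C'\subset C$ where $\ord D'\le e$. Stratifying further by $\ord D'$ and applying Lemma \ref{lem:bar} shows that it has motive $M(C')$.

It remains to bound the codimension of $C\setminus C'$. The generic arc of an irreducible component is not contained in $D''$, because the translates of $u(\gamma)$ are Zariski dense in $\AA^n$. So this arc lies in one of the strata of Lemma \ref{lem:strata} for $D'$, of contact order greater than $e$. The codimension is therefore at least $\lambda'e$ for a fixed $\lambda'>0$, and (H3) applies.
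\end{proof}

\subsection{The product}
Suppose the markings $p$ are divided into groups $p^1,\dots,p^k$, and that markings in different groups differ by units on $T$. Let $\bZ_\bullet(p^1|\dots|p^k)$ be the open subtower of the fiber product of the $\bZ_\bullet(p^i)$ over $T$ where all supports are disjoint and the total degree is at most $e$. Taking unions slot by slot gives an admissible map
\[
\mu:\bZ_\bullet(p^1|\dots|p^k)\to\bZ_\bullet(p).
\]

\begin{lemma}\label{lem:fact}
The pullback $\mu^*$ is an isomorphism on motives, over every saturated locally closed subset of $\bZ_\bullet(p)$.
\end{lemma}
\begin{proof}
By localization it is enough to work over a subset $\langle W\rangle$. Its preimage is described as in the proof of Lemma \ref{lem:bar}, with each $y_i$ replaced by a $k$-tuple of points of $\bY$. The same extra degeneracy shows that its motive is $M(W)$.
\end{proof}

If each group is a single marking, translation in $t$ identifies $\bZ_\bullet(p_1|\dots|p_k)$ with an open subtower of $T\times\bZ_\bullet(0)^k$. External product, restriction and $(\mu^*)^{-1}$ then give
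\[
\kappa:\sH(T)\otimes\sH(\bZ_\bullet(0))^{\otimes k}\to\sH(\bZ_\bullet(p)).
\]
Consider the markings $(0,\eps)$ over the line with coordinate $\eps$. The map $\kappa$ is defined over $\Gm$. The fiber of $\bZ_\bullet(0,\eps)$ over $\eps=0$ is $\bZ_\bullet(0)$, with codimensions increased by one.

\begin{definition}
The \emph{stringy product} of $\alpha,\beta\in\sH(\bZ_\bullet(0))$ is
\[
\alpha\star\beta=\partial\,\kappa(\{\eps\}\otimes\alpha\otimes\beta),
\]
where $\partial$ is the boundary map from $\eps\ne0$ to $\eps=0$.
\end{definition}

The product adds degrees. It comes from a morphism in $DM$, so it respects Hodge structures and commutes with the cycle class map. It also commutes with restriction in $e$ and with change of $D$, since these maps are defined for all markings and commute with $\mu$. So it induces canonical products on $A^*_{st}(X,\Delta)$ and $H^*_{st}(X,\Delta)$.

\begin{theorem}\label{thm:ring}
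The product $\star$ makes $A^*_{st}(X,\Delta)$ a commutative ring and $H^*_{st}(X,\Delta)$ a supercommutative ring.
\end{theorem}
\begin{proof}
\emph{Commutativity.} Translating by $-\eps$ shows that exchanging the factors replaces $\{\eps\}$ by $\{-\eps\}$. The difference is $\{-1\}$ times $\partial\kappa(1\otimes\alpha\otimes\beta)$. In singular cohomology $\{-1\}=0$. For Chow classes, $\partial\kappa(1\otimes\alpha\otimes\beta)$ lies in a group $H^{2i+1,i}(\bZ_\bullet(0))$, which is zero.

\emph{Associativity.} Take $T=\AA^2$ with coordinates $a,b$, put $c=a+b$, and let $p=(0,a,c)$. Let $T^\circ$ be the complement of the three lines $p_i=p_j$, and put
\[
\xi=\kappa(\{a,b\}\otimes\alpha_1\otimes\alpha_2\otimes\alpha_3)\in\sH(\bZ_\bullet(p)|_{T^\circ}).
\]
The boundary of $\xi$ is a class over the union of the three lines. Restrict it to the three punctured lines and take the boundaries at the origin. By exactness of the localization sequence, these three second boundaries have sum zero.

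Let $L$ be the punctured line $p_i=p_j$, let $k$ be the third index, and let $g$ be one of $\pm(p_k-p_i)$ and $\pm(p_k-p_j)$. Listing the markings in the order $i,j,k$, we claim that
\begin{equation}\label{eq:residue}
\partial_L\,\kappa(\{p_j-p_i,g\}\otimes\alpha_i\otimes\alpha_j\otimes\alpha_k)=\kappa(\{g|_L\}\otimes(\alpha_i\star\alpha_j)\otimes\alpha_k).
\end{equation}
Indeed, $(p_j-p_i,g)$ embeds the complement of the other two lines as an open subset of $\AA^1\times\Gm$. Over it, $\bZ_\bullet(p_i,p_j|p_k)$ is open in $\bZ_\bullet(0,\eps)\times\Gm\times\bZ_\bullet(0)$. The union map for three groups factors through this tower. So by Lemma \ref{lem:fact}, the class whose boundary we take is the restriction of the external product of $\kappa(\{\eps\}\otimes\alpha_i\otimes\alpha_j)$, $\{g\}$ and $\alpha_k$. Boundary maps commute with external products and admissible pullbacks, which proves \eqref{eq:residue}.

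By \eqref{eq:residue}, the line $a=0$ contributes $(\alpha_1\star\alpha_2)\star\alpha_3$. Since $\{a,b\}=-\{b,a\}$, the line $b=0$ contributes $-\alpha_1\star(\alpha_2\star\alpha_3)$. The Steinberg relation $\{c/a,-b/a\}=0$ gives $\{a,b\}=\{c,b\}-\{c,-a\}$. As $b=-a$ on the line $c=0$, that line contributes zero.

\emph{Unit.} Let $U\subset\bZ_\bullet(0)$ be the subset where the germ at $0$ is smoothable. Then $U_0$ is the preimage of $\bY$ under $\bD(0)\to\bD(\emptyset)$. So $U$ is closed of pure codimension zero, and we put $1=[U]$.

Let $Q\subset\bZ_\bullet(0,\eps)$ be the closed subset where all germs away from $0$ are smoothable. Forgetting the second marking is an admissible map $g:Q\to\AA^1\times\bZ_\bullet(0)$, and it is the identity over $\eps=0$. Over $\Gm$, the tower $\mu^{-1}Q$ is open in $\Gm\times\bZ_\bullet(0)\times U$. The map $g\mu$ is simplicially homotopic to the projection onto $\Gm\times\bZ_\bullet(0)$. The homotopy consists of the admissible maps that send $(z;y_1,\dots,y_j\,|\,z';y'_1,\dots,y'_j)$ to
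\[
(z;\ y_1,\dots,y_i,\ z'\cup y'_1\cup\dots\cup y'_i,\ y_{i+1}\cup y'_{i+1},\dots,y_j\cup y'_j),\qquad 0\le i\le j,
\]
where the marking of $z'$ is forgotten. Hence $\kappa(\{\eps\}\otimes\alpha\otimes1)$ is the pushforward from $Q$ of $g^*(\{\eps\}\boxtimes\alpha)$. Its boundary is $\alpha$.
\end{proof}

\section{Stringy Chow rings of orbifolds}

We now specialize to a smooth separated Deligne--Mumford stack $\cX$ with trivial generic stabilizer and quasi-projective coarse space $X$. Put $\Delta=\sum(1-1/r_j)\Delta_j$, where $r_j$ is the order of the generic stabilizer along $\Delta_j$. Then $K_{\cX}$ is the pullback of $K_X+\Delta$, and the pair is klt. Over $X^\circ$ the stack $\cX$ is the root stack $\cX^\circ$ \cite{GS}. In particular $\cX\to X$ is an isomorphism over $V$. Fix a common multiple $\ell$ of the orders of the stabilizers.

\subsection{Background on the orbifold product}
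Let $\I$ be the inertia stack and $\II=\I\times_{\cX}\I$. Below, $H$ ranges over isomorphism classes of groups of order dividing $\ell$ with an ordered pair of generators $g,h$. Then $\II=\coprod_H\II_H$, where $\II_H$ is the stack of representable maps $BH\to\cX$. The elements $g$, $h$ and $gh$ give maps $ev_1,ev_2,\overline{ev}_3:\II_H\to\I$. Let $\tau:\Sigma_H\to\PP^1$ be the $H$-cover with monodromies $g,h,(gh)^{-1}$ at $0,1,\infty$.

The rings $A^*_{st}(\cX)$ and $H^*_{st}(\cX)$ are the groups $A^*(\I)$ and $H^*(\I,\ZZ)$, with degrees shifted by the age, and with product
\begin{equation}\label{eq:AGV}
\alpha\star\beta=\sum_H\overline{ev}_{3,*}\big(ev_1^*\alpha\cup ev_2^*\beta\cup c_{top}(Ob_H)\big),\qquad Ob_H=\big(H^1(\Sigma_H,\cO)\otimes T_{\cX}\big)^H .
\end{equation}
This is the product of \cite{AGV}, with the stack of three-pointed genus zero twisted maps of degree zero identified with $\II$; see \cite{FG,EJK} and \cite[Section 2]{KLWX}.

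\begin{theorem}\label{thm:orb}
There are isomorphisms of graded rings $A^*_{st}(\cX)\cong A^*_{st}(X,\Delta)$ and $H^*_{st}(\cX)\cong H^*_{st}(X,\Delta)$.
\end{theorem}

The rest of this section is the proof.

\subsection{Twisted multi-discs}
Let a finite group $H$ act on a finite flat cover $C\to T\times\AA^1$, with quotient $T\times\AA^1$ and freely away from the markings. Put $\cC=[C/H]$. Let $\bN(\cC)$ be the functor of multi-discs $(q,\gamma)$ together with a representable lift $\xi:\cC_A\to\cX$ of $\gamma$.

\begin{lemma}\label{lem:N}
The map $\bN(\cC)\to\bD(p)$ is the base change of a separated quasi-finite morphism to some $\bD_m(p)$. The tower $\bN(\cC)$ is smooth over $T$, with tangent lattice $\Gamma(\cC_A,\xi^*T_{\cX})$.
\end{lemma}
\begin{proof}
Stabilizers act faithfully on $T_{\cX}$. So $\cX=[P/GL_n]$, where the frame bundle $P$ is a scheme affine over $X$. The frame $\partial/\partial u$ identifies $P|_V$ with $V\times GL_n$.

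Put $B=\cO(C_A)$. A lift $\xi$ gives an $H$-invariant locally free $B$-lattice $\Lambda=\xi^*T_{\cX}\subset B[1/\pi]^n$. It is determined by $(\gamma,\Lambda)$ up to unique isomorphism, as $\pi$ is a nonzerodivisor. A pair $(\gamma,\Lambda)$ comes from a map to $\cX$ exactly when, for local bases $\beta$ of $\Lambda$, the point $(\gamma,\beta)$ of $P$ over $B[1/\pi]$ is defined over $B$. The map is representable exactly when the stabilizers of $C$ act faithfully on the fibers of $\Lambda$.

The entries of $\beta^{\pm1}$ are functions on $P|_V$, with poles of bounded order along $D$. So $\pi^cB^n\subset\Lambda\subset\pi^{-c}B^n$ for a fixed $c$, and the possible $\Lambda$ form a locally closed subscheme of a Quot scheme. That $(\gamma,\beta)$ is defined over $B$ means that finitely many local generators of the $\cO_X$-algebra $\cO_P$ have no polar part. This is a closed condition, and it involves $\gamma$ only modulo a fixed power of $\pi$. By Lemma \ref{lem:newton} it descends to some $\bD_m(p)$.

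Since $\cC_A$ is cohomologically affine and $\cX$ is smooth, deformations of $\xi$ are unobstructed, with tangent space $\Lambda^H$. This injects into $A[1/\pi]^n$. So the map to $\bD(p)$ is unramified, hence quasi-finite.
\end{proof}

We need three cases. With no marking, put $\widetilde\bY=\bN(\AA^1)$. With the marking $0$, put $\bN(0)=\coprod_{r\mid\ell}\bN([\Spec\CC[t^{1/r}]/\mu_r])$.

The third case has markings $(0,s^\ell)$ over the line with coordinate $s$. Given $H$, let $r$ be the order of $gh$, and let $S\subset\Sigma_H$ be the reduced fiber over $\infty$. Consider the section ring
\[
R_H=\bigoplus_{j\ge0}H^0(\Sigma_H,\cO(jS))\,\sigma^j,\qquad t=\tau\sigma^r .
\]
It is normal of dimension two, so it is finite and flat over its ring of invariants $\CC[\sigma,t]$. Near a point of $S$, use the local parameter $z=\tau^{-1/r}$ and put $\lambda=\sigma/z$. In these coordinates the cover is $(z,\lambda)\mapsto(\sigma,t)=(z\lambda,\lambda^r)$, which is \'etale for $t\neq0$. So $H$ acts freely away from $t=0$ and $t=\sigma^r$. Let $C_H$ be the base change of $\Spec R_H$ by $\sigma=s^{\ell/r}$, and put $\cC_H=[C_H/H]$.

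The fiber of $C_H$ over $s=0$ has coordinate ring
\[
O_H=\bigoplus_j H^0(\cO(jS))/H^0(\cO((j-1)S))\ \subset\ \widetilde O_H=\prod_{S}\CC[\lambda].
\]
It is reduced, so $C_H$ is normal, and stays normal after dominant base change to a discrete valuation ring. The ring $\widetilde O_H$ is its normalization, and $[\Spec\widetilde O_H/H]=[\Spec\CC[t^{1/r}]/\mu_r]$ with monodromy $gh$. In degree $j\ge1$, the quotient $\widetilde O_H/O_H$ is the kernel of the surjection $H^1(\cO((j-1)S))\to H^1(\cO(jS))$. Summing over $j$ gives an isomorphism of representations of $H$,
\begin{equation}\label{eq:gaps}
(\widetilde O_H/O_H)_{>0}\cong H^1(\Sigma_H,\cO).
\end{equation}

Over $s\ne0$, the stack $\cC_H$ is the root stack along $t=0$ and $t=s^\ell$, of the orders of $g$ and $h$. So there $\bN(\cC_H)$ depends only on these two orders. Define $\bN(0,s^\ell)$ by gluing the towers $\bN(\cC_H)$ with equal orders along $s\ne0$. It is smooth over $\AA^1$. The next lemma shows in particular that it is separated.

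\begin{lemma}\label{lem:finite}
Forgetting $\xi$ defines finite maps
\[
\widetilde\bY\to\bY,\qquad\bN(0)\to\bZ(0),\qquad\bN(0,s^\ell)\to\bZ(0,s^\ell).
\]
The first two are bijective, and the third is bijective over $s\ne0$.
\end{lemma}
\begin{proof}
We first show that each map to $\bD(p)$ is proper. For schemes of finite type over $\CC$, it is enough to check the valuative criterion on $\CC[[\varpi]]$-points whose generic point lies in a given dense open set. So take a multi-disc over $\CC[[\varpi]]$ with a lift over $\CC((\varpi))$, and with $s\ne0$ in the third case. We show that the lift extends uniquely.

The ring $A$ is a product of rings $B=\CC[[\varpi,t-a]]$. On such a factor, $\gamma$ lands in an \'etale chart of $X$ over which $\cX=[U/\Gamma]$, with $\Gamma$ a stabilizer group. Pulling back $U$ gives a $\Gamma$-torsor $Q$ over $\Spec B[1/\pi]$. Since $C_B$ is normal and $U\to U/\Gamma$ is finite, $\gamma$ lifts to $\cC_B$ exactly when $Q$ extends over $C_B$, and the lift is then unique. The generic lift shows that $Q$ is unramified along the components of $\pi=0$ other than the markings, and has the prescribed inertia along the markings. By purity of the branch locus, $Q$ extends to the complement of the markings. If at most one marking passes through the closed point of $\Spec B$, Abhyankar's lemma gives the required lift.

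Otherwise we may assume $s=\varpi^k$ with $k>0$. The curve $t(t-\varpi^{k\ell})=0$ is quasi-homogeneous, so its complements in $\Spec B$ and in $\AA^2$ have the same finite \'etale covers. By the Zariski--van Kampen theorem, such a cover is determined by its restriction to the line $\varpi=1$. Let $g,h\in\Gamma$ be the monodromies of $Q$ on that line around $t=0$ and $t=1$, and put $H=\langle g,h\rangle$. Then $Q$ is induced from the $H$-torsor $C_H$, so $\gamma$ has a representable lift to $\cC_H$. Conversely, $(C_{H'})_B$ is strictly local for every $H'$. So a representable lift to $\cC_{H'}$ exhibits $Q$ as induced from $C_{H'}$ along an injection $H'\to\Gamma$, and $H'=H$. This proves properness, and finiteness follows from Lemma \ref{lem:N}.

The image of $\widetilde\bY$ is closed and contains the regular multi-discs. These are dense in it. Indeed, $\cX\setminus\cX^\circ$ has codimension at least two, and evaluation at a marking moving in $\AA^1$ is smooth, so the multi-discs that meet $\cX\setminus\cX^\circ$ have codimension at least one. Thus the image is $\bY$, and a germ is smoothable exactly when it lifts to $\cX$. Finally, a germ that is generically in $V$ has a representable lift to exactly one root stack of the disc, and that lift is unique. The remaining claims follow.
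\end{proof}

Form simplicial towers $\bN_\bullet(p)$ from $\bN(p)$ and $\widetilde\bY$ as in Section \ref{sec:groups}. They are smooth, and have levelwise finite maps $\varphi:\bN_\bullet(p)\to\bZ_\bullet(p)$. Pushforward of cycles along $\varphi$ commutes with pullback along all structure maps. For unions and degeneracies the squares are cartesian, and for the last face we use that $\widetilde\bY\to\bY$ is birational. In the same way, $\varphi_*$ commutes with $\mu^*$ and with external products.

\subsection{Proof of Theorem \ref{thm:orb}}

\subsubsection{The additive isomorphism}
Let $\bJ_c$ be the stack of twisted jets, that is, of representable maps $[\Spec(\CC[t^{1/r}]/(t^c))/\mu_r]\to\cX$ for $r\mid\ell$. The maps $\bJ_{c+1}\to\bJ_c$ and $\bJ_c\to\I$ are iterated affine bundles \cite{Y1,Y2}. Take $c>e$, and let $\bJ_c^{\le e}$ be the open substack of jets of contact order at most $e$ with $D$. A jet with a nontrivial automorphism lies in a fixed locus, hence in $D$. So $\bJ_c^{\le e}$ has trivial stabilizers. It is a scheme, since the coarse space of $\bJ_c$ is affine over $X$. The codimension of its complement tends to infinity with $e$, because the twisted arcs contained in $D$ have measure zero \cite{Y2}. So in any given degree, $\sH(\I)\to\sH(\bJ^{\le e}_c)$ is an isomorphism for large $e$.

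The map $\bN_\bullet(0)\to\bJ_c^{\le e}$ is smooth. Stratify the target by the contact order. By the proof of Lemma \ref{lem:bar}, the preimage of a stratum has the motive of the tower of twisted arcs over that stratum. So pullback along this map is an isomorphism.

Suppose the monodromy acts on $T_{\cX}$ with eigenvalues $\exp(2\pi\sqrt{-1}\,c_i)$, where $0\le c_i<1$. Then the tangent lattice of $\bN(0)$ at the origin is spanned by $t^{c_i}$ times an eigenbasis of $\xi^*T_{\cX}$. By \eqref{eq:codim}, the codimension of $\bN(0)$ is the age $\sum c_i$. Writing $ev:\bN_\bullet(0)\to\I$ for the evaluation, Lemma \ref{lem:finite} and (H1) now show that
\[
\Phi=\varphi_*\circ ev^*
\]
is an isomorphism of graded groups from $A^*_{st}(\cX)$ to $A^*_{st}(X,\Delta)$, and likewise for $H^*_{st}$.

\subsubsection{Reduction to the special fiber}
Points of $\Sigma_H$ over $0$ and $1$ with monodromies $g$ and $h$ give sections of $C_H$ over the $s$-line, fixed by $g$ and $h$. Restricting $\xi$ to them defines $ev_1,ev_2:\bN(\cC_H)\to\I$. Over $s\neq0$ these are the evaluations defined by the roots of $t$ and $t-s^\ell$, because the required roots of $s^\ell$ are powers of $s$. So they glue to maps on $\bN_\bullet(0,s^\ell)$. Put $\eta=ev_1^*\alpha\cup ev_2^*\beta$. Over $s\neq0$, the class $\mu^*\eta$ is the external product of $ev^*\alpha$ and $ev^*\beta$. Hence
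\[
\varphi_*(\{s\}\cup\eta)=\kappa(\{s\}\otimes\Phi\alpha\otimes\Phi\beta).
\]
Pushforward along $s\mapsto\eps=s^\ell$ sends $\{s\}$ to $\{\pm\eps\}$, commutes with $\partial$, and is the identity on the special fiber. The sign has no effect, as we saw in the proof of commutativity. So (H2) gives
\begin{equation}\label{eq:special}
\Phi\alpha\star\Phi\beta=\varphi_*(\eta|_{s=0}).
\end{equation}

\subsubsection{Computation on the special fiber}
The special fiber is the disjoint union over $H$ of the simplicial towers built from $\bN([\Spec O_H/H])$. Enlarge $c$ so that $t^c\widetilde O_H\subset O_H$. Let $\bJ_H$ be the stack of representable maps $[\Spec(O_H/t^c\widetilde O_H)/H]\to\cX$. The ring $O_H$ is the fiber product of $\widetilde O_H$ and $O_H/t^c\widetilde O_H$ over $\widetilde O_H/t^c\widetilde O_H$. Vector bundles and maps to schemes patch along such a square, hence so do maps to $\cX=[P/GL_n]$. Therefore the part of the special fiber indexed by $H$ is
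\[
\bN_\bullet(0)\times_{\bJ_c}\bJ_H .
\]
On it, $\eta$ is pulled back from $\II_H$ by evaluation at the vertex of $\Spec O_H$.

Factor $\bJ_H\to\bJ_c$ as
\[
\bJ_H\xrightarrow{\ \iota\ }\bJ_c\times_{\I}\II_H\longrightarrow\bJ_c,
\]
where the second map is a base change of $\overline{ev}_3$. The source and target of $\iota$ are iterated affine bundles over $\II_H$, and the constant jets are a common section. In equivariant \'etale coordinates on $\cX$, the map $\iota$ is the linear inclusion
\[
\big((O_H/t^c\widetilde O_H)_{>0}\otimes T_{\cX}\big)^H\subset\big((\widetilde O_H/t^c\widetilde O_H)_{>0}\otimes T_{\cX}\big)^H ,
\]
which is also its derivative along the section. So $\iota$ is a closed immersion, and by \eqref{eq:gaps} its normal bundle along the section is $Ob_H$. Homotopy invariance and the self-intersection formula show that $\iota_*1$ is the pullback of $c_{top}(Ob_H)$.

By the projection formula and smooth base change, the pushforward of $\eta|_{s=0}$ to $\bN_\bullet(0)$ is $ev^*$ of the class \eqref{eq:AGV}. With \eqref{eq:special}, this gives $\Phi\alpha\star\Phi\beta=\Phi(\alpha\star\beta)$. \qed

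\section{The structure of the stringy rings}

We return to an arbitrary pair $(X,\Delta)$, with the notation of Section \ref{sec:groups}.

\subsection{Finite generation}
Let $\mathbf 1_i$ be the $i$th unit vector, and let $\Theta_i\subset\bZ_\bullet(0)$ be the closure of $\langle C_{\mathbf 1_i}\rangle$. It is saturated, since the structure maps are open, and it has pure codimension $a_i$. Let $\theta_i\in H^{2a_i}_{st}(X,\Delta)$ be its class. In this subsection all groups are taken in the limit $e\to\infty$.

\begin{lemma}\label{lem:shift}
Multiplication by $\theta_i$ lifts to compatible maps $H^*(F^k)\to H^*(F^{k+b_i})$, and these are compatible with maps
\[
H^*(F^k\setminus F^{k+1})\to H^*(F^{k+b_i}\setminus F^{k+b_i+1}).
\]
The latter send $H^*(C_\nu)$ into $H^*(C_{\nu+\mathbf 1_i})$. If $\nu_i>0$, so that both groups equal $H^*(\wE_I)$, this map is the identity.
\end{lemma}
\begin{proof}
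Let $Q^k\subset\bZ_\bullet(0,\eps)$ be the closed subset where $\gamma^*\fb\subset t^k(t-\eps)^{b_i}A$, and where either $\eps=0$ or the germ at $\eps$ lies in $\Theta_i$. Its fiber over $0$ is $F^{k+b_i}$. Over $\Gm$ it is the subset where the two marked germs lie in $F^k$ and $\Theta_i$. So the formula $\partial\kappa(\{\eps\}\otimes\alpha\otimes[\Theta_i])$, applied on $Q^k$ and on $Q^k\setminus Q^{k+1}$, defines the required maps.

The boundary map of $Q^k\setminus Q^{k+1}$ can be computed on any saturated neighborhood of the special fiber. Take the one where $\gamma^*\fb$ equals $t^k(t-\eps)^{b_i}A$ near the markings. There $\gamma$ lifts to $\wX$ near the markings, as in Lemma \ref{lem:strata}, and the degrees of the pullbacks of the $E_j$ are locally constant. For $\eps\neq0$, the germ at $\eps$ lies in $C_{\mathbf 1_i}$, since $\langle C_{\mathbf 1_i}\rangle$ is closed in $F^{b_i}\setminus F^{b_i+1}$. So the piece of the neighborhood with degrees $\nu+\mathbf 1_i$ is $\langle W\rangle$, where $W$ is the tower of maps $\Spec R[t]^\wedge_{t(t-\eps)}\to\wX$ that pull $E_j$ back to $\nu_j[0]+\delta_{ij}[\eps]$. Its special fiber is $C_{\nu+\mathbf 1_i}$, which proves the second claim.

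Suppose $\nu_i>0$. For $j\in I$, divide the equation of $E_j$ by $t^{\nu_j}(t-\eps)^{\delta_{ij}}$ and evaluate at $t=0$. This gives a map $W\to\AA^1\times\wE_I$, which is smooth by a computation in local coordinates adapted to $E$. Over $\eps=0$ it is the leading coefficient map of $C_{\nu+\mathbf 1_i}$. Over $\Gm$ it differs from the leading coefficient map of $C_\nu$ by the automorphism of $\Gm\times\wE_I$ that scales the $i$th normal vector by $-\eps$. By the K\"unneth formula, this automorphism changes $1\boxtimes\alpha$ by a multiple of $\{\eps\}$, so it fixes $\{\eps\}\boxtimes\alpha$. Thus the class whose boundary we take is the pullback of $\{\eps\}\boxtimes\alpha$, and its boundary is $\alpha$.
\end{proof}

\begin{theorem}\label{thm:fg}
The ring $H^*_{st}(X,\Delta)$ is a finite module over the subring generated by the $\theta_i$. In particular it is finitely generated over $\ZZ$.
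\end{theorem}
\begin{proof}
By Lemma \ref{lem:shift}, the group $G=\bigoplus_\nu H^*(C_\nu)$ is a module over the free associative ring on the $\theta_i$. Filter it by the submodules $|\operatorname{supp}\nu|\ge j$. This is a finite filtration. Its quotients are finite sums of modules $H^*(\wE_I)[\theta_i:i\in I]$, on which the $\theta_i$ with $i\notin I$ act by zero. These are Noetherian, so $G$ is Noetherian.

The images of the maps $H^*(F^k)\to H^*(F^k\setminus F^{k+1})$ form a submodule of $G$. This submodule surjects onto the associated graded module of $H^*_{st}(X,\Delta)$, for the filtration by the images of the $H^*(F^k)$. So the associated graded module is finitely generated. The filtration is finite in each degree by Lemma \ref{lem:strata}, and the theorem follows.
\end{proof}

\begin{corollary}
The series $\sum_j\operatorname{rank}H^j_{st}(X,\Delta)\,x^j$, multiplied by $\prod_i(1-x^{2a_i})$, is a polynomial in a fractional power of $x$. The total rank is finite if and only if every $\theta_i$ is nilpotent in $H^*_{st}(X,\Delta)_\QQ$.
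\end{corollary}
\begin{proof}
Both statements hold for any graded ring that is a finite module over the subring generated by the $\theta_i$.
\end{proof}

\subsection{Example}
Let $X$ be a quasi-projective $\QQ$-Gorenstein toric variety, with fan $\cF$ in a lattice $N$, and let $\Delta=0$. Let $\rho$ range over the primitive generators of the rays. Let $a$ be the function on $|\cF|$ that is linear on cones and has $a(\rho)=1$. The \emph{deformed group ring} $\ZZ[N]^{\cF}$ has a basis $y^v$, for $v\in N\cap|\cF|$, with $\deg y^v=a(v)$. The product $y^vy^w$ is $y^{v+w}$ if $v$ and $w$ lie in a common cone, and is zero otherwise.

\begin{proposition}\label{prop:toric}
There is an isomorphism of graded rings
\[
A^*_{st}(X)\cong\ZZ[N]^{\cF}\Big/\Big(\sum_\rho\langle m,\rho\rangle y^\rho:\ m\in N^\vee\Big).
\]
\end{proposition}
\begin{proof}
Choose $D$ so that $V$ is the torus, and choose a toric resolution. The strata of Lemma \ref{lem:strata} are then the orbits $C_v$ of the arcs $t^v$, for $v\in N\cap|\cF|$. The orbit $C_v$ has codimension $a(v)$, and $\wE_I\cong V$. Let $y^v$ be the class of the closure of $\langle C_v\rangle$.

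Near the origin and after a finite base change, a multi-disc over $\CC[[\varpi]]$ has the form
\begin{equation}\label{eq:toricdisc}
g\cdot\prod_k(t-c_k)^{v_k},\qquad g\in V(\CC[[\varpi,t]]),\quad c_k\in\varpi\CC[[\varpi]],
\end{equation}
with all $v_k$ in one cone. This is because $\CC[[\varpi,t]]$ is local and factorial. The special germ has type $\sum v_k$. In particular the subsets $\{a\ge i\}$ are closed, and the type of a smoothable germ is a sum of $\rho$'s in one cone.

A torus has $H^{2k,k}=0$ for $k\neq0$ and $H^{2k-1,k}=0$ for $k\ne1$. So localization along $\{a\ge i\}$ gives an exact sequence
\[
\bigoplus_{a(v)=i-1}\cO(V)^\times\to\bigoplus_{a(v)=i}\ZZ y^v\to A^i_{st}(X)\to0 .
\]
The first map takes the divisor of a unit on the closure of its stratum. The character $m$ gives the unit on $C_v$ that is the leading coefficient of $m(\gamma)$. By \eqref{eq:toricdisc}, the boundary strata of codimension one have type $v+\rho$, with $v$ and $\rho$ in a common cone. Near $C_{v+\rho}$ the closure is the smooth family $g\,t^v(t-c)^\rho$, on which the unit has order $\langle m,\rho\rangle$ along $c=0$. So the image of the first map is spanned by the products $y^v\sum_\rho\langle m,\rho\rangle y^\rho$, computed in $\ZZ[N]^{\cF}$.

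It remains to identify the product. The class $y^v\star y^w$ is the divisor of $\eps$ on the closure of the locus with germs of type $v$ at $0$ and type $w$ at $\eps$. By \eqref{eq:toricdisc}, this closure misses $\eps=0$ unless $v$ and $w$ lie in a common cone. In that case it meets $\eps=0$ in the stratum of $v+w$ and in strata of larger codimension. Near $C_{v+w}$ it is the family $g\,t^v(t-\eps)^w$, which is smooth over $\AA^1$. Hence $y^v\star y^w=y^{v+w}$.
\end{proof}

\begin{remark}\label{rem:conifold}
For the surface $\AA^2/\mu_2$, the proposition gives $\ZZ[y,z]/(2y,\,z^2-y^2)$. This is the integral stringy Chow ring of $[\AA^2/\mu_2]$, as Theorem \ref{thm:orb} requires.

The threefold node is not a quotient singularity. Its deformed group ring is $\ZZ[y_1,\dots,y_4]/(y_1y_3-y_2y_4)$, and the linear relations are $y_1=-y_2=y_3=-y_4$. So its stringy Chow ring is the polynomial ring $\ZZ[y_1]$ on the class of a plane, and $y_1^2=y^{\rho_1+\rho_3}$ is the class of the exceptional divisor of the blowup of the vertex. The Chow ring of either small resolution is the quotient by $y_1^2$.
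\end{remark}

\end{document}
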